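\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M_{\mathcal C}}
\newcommand{\Ms}{\mathcal M_{\mathcal C}^s}
\newcommand{\G}{\mathcal G}
\newcommand{\SU}{\operatorname{SU}(2)}
\newcommand{\Pin}{\operatorname{Pin}(2)}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\begin{document}

\title[Flexibility and optimal density on moduli spaces]{Local Flexibility and Optimal Density of Orbits on Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
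The mapping class group of a surface of positive genus acts on the moduli space of flat $\SU$-connections with fixed boundary holonomy. By a theorem of Previte and Xia, as corrected by Golsefidy and Tamam, a connection with dense holonomy has a dense orbit, except on two families of moduli spaces. We strengthen this in two ways on all the other moduli spaces of dimension at least four. First, such a connection has a neighborhood on which every compactly supported Hamiltonian diffeomorphism is a $C^\infty$-limit of mapping classes. These may be taken from any subnormal subgroup that acts through an infinite group. Second, the mapping classes of word length $O(\log(1/\epsilon))$ already give an $\epsilon$-dense part of the orbit. This rate is optimal.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact connected oriented surface of genus $g\ge1$, with boundary loops $C_1,\dots,C_n$, $n\ge0$. Fix traces $\mathcal C=(c_1,\dots,c_n)\in[-2,2]^n$.

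\begin{defin}
Let $\mathcal R$ be the set of homomorphisms $\rho:\pi_1(M)\to\SU$ with $\tr\rho(C_i)=c_i$ for all $i$. The moduli space is $\M=\mathcal R/\SU$. A representation is generic if its image is dense in $\SU$, and $\G\subset\M$ is the set of generic classes.
\end{defin}

The irreducible classes form a symplectic manifold $(\Ms,\omega)$ whose volume $\mu$ is finite. The mapping class group $\Gamma=\pi_0(\operatorname{Diff}^+(M,\partial M))$ acts on $\M$ and preserves $\omega$.

\begin{thm}[Goldman \cite{Go2}]\label{thm:goldman}
The measure $\mu$ is ergodic for $\Gamma$.
\end{thm}

The main theorem of Previte and Xia \cite{PX} asserts that every generic class has a dense $\Gamma$-orbit. Golsefidy and Tamam found counterexamples on the two-holed torus and on the twisted moduli space of genus two, and corrected the statement \cite{GT1,GT2}. To set these cases aside, number the boundary loops so that $c_i\ne\pm2$ exactly for $i\le m$, and put $\sigma=\prod_{i>m}(c_i/2)=\pm1$.

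\begin{defin}
The pair $(M,\mathcal C)$ is admissible if $d=6g-6+2m\ge4$ and neither of the following holds:
\begin{enumerate}
\item $g=1$, $m=2$ and $c_1=-\sigma c_2$;
\item $g=2$, $m=0$ and $\sigma=-1$.
\end{enumerate}
\end{defin}

Here $d$ is the dimension of $\M$. All closed surfaces of genus at least two are admissible, and so are all pairs with $g\ge3$. \emph{We assume from now on that $(M,\mathcal C)$ is admissible.}

\begin{thm}[\cite{PX,GT1,GT2}]\label{thm:PX}
Every generic class has a dense $\Gamma$-orbit in $\M$.
\end{thm}

Since the exact hypotheses matter, the Appendix contains a short proof of this form of the theorem.

Theorem~\ref{thm:PX} concerns the motion of a single point. Our first result says that a whole neighborhood can be moved in a prescribed way, and that the symplectic form is the only local constraint. Write $\Ham(U)$ for the group of compactly supported Hamiltonian diffeomorphisms of an open set $U\subset\Ms$. A subgroup $\Lambda\subset\Gamma$ is \emph{flexible on $U$} if every element of $\Ham(U)$ is a limit of elements of $\Lambda$, in the $C^\infty$-topology on compact subsets of $U$. Recall that $\Lambda$ is \emph{subnormal} if there is a finite chain $\Lambda=\Lambda_k\lhd\dots\lhd\Lambda_0=\Gamma$.

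\begin{thm}\label{thm:flex}
Let $\Lambda$ be $\Gamma$, or any subnormal subgroup of $\Gamma$ that acts on $\M$ through an infinite group. Then every generic class has a neighborhood on which $\Lambda$ is flexible.
\end{thm}

\begin{cor}\label{cor:main}
For every such $\Lambda$:
\begin{enumerate}
\item Let $\phi$ be a germ of a symplectic diffeomorphism from $x\in\G$ to $y\in\G$. On some neighborhood of $x$, $\phi$ is a $C^\infty$-limit of elements of $\Lambda$.
\item Every generic class has a dense $\Lambda$-orbit in $\M$.
\item Every $\Lambda$-invariant Radon measure on $\G$ is a multiple of $\mu$.
\end{enumerate}
\end{cor}

By (1), $\Lambda$ acts minimally on the bundle of symplectic frames over $\G$, and on the bundle of $k$-jets of Darboux charts for every $k$. Theorem~\ref{thm:PX} is the case $k=0$, $\Lambda=\Gamma$.

Our second result gives the speed at which an orbit becomes dense. Let $|\gamma|$ be the word length for a finite generating set of $\Gamma$. The metric on $\M$ is defined in Section~\ref{sec:defs}.

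\begin{thm}\label{thm:rate}
There is a constant $C$ with the following property. For every $x\in\G$ there is $C_x$ such that, for all $0<\epsilon<1/2$, the set
$$\{\gamma x:\ |\gamma|\le C\log(1/\epsilon)+C_x\}$$
is $\epsilon$-dense in $\M$.
\end{thm}

The order $\log(1/\epsilon)$ is optimal, because an $\epsilon$-dense set has at least a constant times $\epsilon^{-d}$ points and balls in $\Gamma$ grow at most exponentially. No Diophantine condition on $x$ or on $\mathcal C$ is needed.

The closest earlier result on subgroups is due to March\'e and Wolff \cite{MW}. For a non-central normal subgroup and a closed surface, they prove that \emph{almost every} orbit is dense. Ergodicity is known for the Johnson kernel \cite{FuM} and the Torelli group \cite{Bo}, and the invariant measures of $\Gamma$ are classified for the four-holed sphere in \cite{CDM}. Corollary~\ref{cor:main} applies, for instance, to the purely pseudo-Anosov normal subgroups of \cite{DGO}, and to their infinite normal subgroups in turn. Mapping classes that converge to the identity on an open set were found by Rebelo and Roeder \cite{RR} on certain complex character varieties of the four-holed sphere and the one-holed torus.

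We do not know whether Theorems~\ref{thm:flex} and~\ref{thm:rate} hold for the one-holed torus, or for the dense orbits in the two excluded families. Theorem~\ref{thm:rate} is proved only for the whole group.

\subsection{Outline of the proof}
Both theorems come from a single point $p\in\Ms$, whose restriction to one handle has finite dihedral image. In Section~\ref{sec:p} we choose $p$ so that the derivatives of its stabilizer are dense in $\Sp(d,\R)$, and so that the stabilizer contains a non-trivial element tangent to the identity.

On a small ball close to $p$, the stabilizer then approximates finitely many prescribed Hamiltonian flows to a prescribed precision. In Section~\ref{sec:flows} an iteration improves this to all flows and all precisions on a fixed ball. The use of commutators near the identity goes back to Zassenhaus, and to Ghys \cite{Gh} for analytic maps. Flows in the closure of a pseudogroup are usually produced with a contraction, as in \cite{LR}, but a symplectic map cannot contract. We combine instead the correction scheme of Solovay and Kitaev \cite{DN} with truncation in the manner of Nash and Moser. In Section~\ref{sec:sub}, flexibility passes to normal subgroups by the displacement trick familiar from proofs of simplicity \cite{Ep}.

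For the rate, Section~\ref{sec:rate} draws two points towards $p$ and corrects their difference once at each scale. Section~\ref{sec:escape} treats targets close to the non-generic classes.

\subsection{Some definitions}\label{sec:defs}
We identify $\SU$ with the unit quaternions, so that the inner product of $x,y\in\SU$ is $\langle x,y\rangle=\frac12\tr(xy^{-1})$. We put $[x,y]=xyx^{-1}y^{-1}$.
\begin{enumerate}
\item A non-central element lies in a unique circle subgroup $T$. Let $T^\perp$ be the set of unit quaternions orthogonal to $T$. The normalizer of $T$ is $T\cup T^\perp$. A representation is $\Pin$ if its image lies in such a group.
\item A \emph{handle} $(A,B)$ is a pair of simple loops that cross at the base point and meet nowhere else \cite{GKM,PX}. A \emph{curve} is a simple closed curve.
\item When a representation is fixed, a loop and its image are denoted by the same letter.
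\item $\dist([\rho],[\rho'])=\min_{k\in\SU}\max_W|k\rho(W)k^{-1}-\rho'(W)|$, where $W$ runs over a fixed finite generating set of $\pi_1(M)$. Every mapping class is Lipschitz for this metric. On $\Ms$ it is locally equivalent to a Riemannian metric.
\end{enumerate}

\section{Twists and Handles}\label{sec:twists}

We use the following standard facts \cite{Go1,Go2,MS}. The space $\Ms$ is a connected real analytic symplectic manifold of dimension $d$, and it is dense in $\M$. Hence $\mathcal R$ is an irreducible real algebraic set.

For a curve $\alpha$, let $f_\alpha=2\cos\theta_\alpha$ be its trace function, with $\theta_\alpha\in[0,\pi]$. Let $\xi_\alpha$ be the Hamiltonian vector field of $f_\alpha$ and $\tau_\alpha$ the Dehn twist. With $\omega$ suitably normalized, the Hamiltonian flow $\Phi_\alpha^t$ of $\theta_\alpha$ on $\{f_\alpha\neq\pm2\}$ is $2\pi$-periodic, and $\tau_\alpha=\Phi_\alpha^{\theta_\alpha}$. Suppose that at $p\in\Ms$ the holonomy of $\alpha$ is non-central, of order dividing $l$. Then $\tau_\alpha^l=\Phi_\alpha^{l(\theta_\alpha-\theta_\alpha(p))}$ near $p$. So $\tau_\alpha^l$ fixes $p$, and its derivative is the transvection
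\begin{equation}\label{eq:trans}
v\longmapsto v\pm\frac{l}{4\sin^2\theta_\alpha(p)}\,\omega(\xi_\alpha,v)\,\xi_\alpha .
\end{equation}

Every handle $(A,B)$ extends to standard generators with the relation
$$K:=[A,B]=\prod_{i=1}^{g-1}[P_i,Q_i]\prod_{j=1}^nC_j .$$
The flow $\Phi_A^t$ replaces $B$ by $B\exp(\pm t\im A/|\im A|)$ and fixes the other generators. The same holds with $A$ and $B$ exchanged. Therefore, for any handle,
\begin{equation}\label{eq:bracket}
\omega(\xi_A,\xi_B)=0\iff\langle\im A,\im B\rangle=0 .
\end{equation}

Let $M'$ be the complement of the one-holed torus carrying $(A,B)$. An embedded disc with $l$ holes in $M'$, with outer boundary $K$, gives a \emph{factorization} $K=x_1\cdots x_l$ by standard loops around its holes. We obtain new factorizations by merging two adjacent factors, or by replacing adjacent factors $(x,y)$ with $(y,y^{-1}xy)$ or $(xyx^{-1},x)$. So if $l\ge2$, each factor $u$ occurs in a factorization $K=uu'$. This applies to every element of
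$$\mathcal U=\{P_i,\ Q_i^{-1}:i<g\}\cup\{C_j:j\le m\}.$$

\begin{lemma}\label{lem:handles}
If $K=uu'$ is a factorization, then $(A,u'B)$, $(u^{-1}A,B)$ and $(u^{-1}A,u'B)$ are handles. The same holds after any sequence of the substitutions $B\mapsto BA^{\pm1}$ and $A\mapsto AB^{\pm1}$.
\end{lemma}

\begin{proof}
Put $\tilde A=u^{-1}A$. Then
\begin{gather*}
[A,u'B]=(Au'A^{-1})\,u,\qquad[\tilde A,B]=u'\,(BuB^{-1}),\\
[\tilde A,u'B]=(\tilde Au'\tilde A^{-1})\,(u'B\,u\,B^{-1}u'^{-1}).
\end{gather*}
In each case the pair and the two factors on the right generate the group of the two-holed torus bounded by $u$ and $u'$, and these factors are conjugates of its boundary loops. By the Dehn--Nielsen--Baer theorem \cite{FM}, they are standard generators. The substitutions are Dehn twists that fix $K$, $u$ and $u'$.
\end{proof}

The next lemma is a variant of one of Goldman and Xia \cite{GX}.

\begin{lemma}\label{lem:span}
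Let $[\rho]\in\Ms$.
\begin{enumerate}
\item Suppose $A$ and $B$ do not commute. Let $\mathcal W$ be a set of words in $A,B$ whose values span the quaternions. Then the cotangent space at $[\rho]$ is spanned by the differentials of the traces of $A$, $B$, $BA$ and $u^{-1}W$, for $u\in\mathcal U$ and $W\in\mathcal W$.
\item The $df_\alpha$ with $\alpha$ non-separating span the cotangent space at $[\rho]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The traces of $A,B,BA$ are local coordinates on non-commuting pairs up to conjugation. So a tangent vector killed by all the differentials comes from a first order deformation that fixes $A$ and $B$. The variation of $u^{-1}$ then pairs trivially with every quaternion, and is zero.

(2) Non-separating simple loops generate $\pi_1(M)$, so some handle has $A$ non-central. If $A$ commuted with $B$ and with all the $u'B$, then $\rho$ would be abelian. After changing the handle, we may thus assume that $A$ and $B$ do not commute. Take $\mathcal W=\{1,A,AB,ABA\}$, which spans because $ABA=\tr(AB)A-B^{-1}$. By Lemma~\ref{lem:handles}, each $u^{-1}W$ is a non-separating curve or a boundary loop.
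\end{proof}

Let $\chi:\pi_1(M)\to\{\pm1\}$ be a non-trivial character with $\chi(C_i)=1$ whenever $c_i\neq0$. Multiplication by $\chi$ is a symplectic involution of $\Ms$. An irreducible class is $\Pin$ exactly when some such $\chi$ fixes it, and $\chi$ is unique unless the image is the quaternion group. The other non-generic irreducible classes have binary tetrahedral, octahedral or icosahedral image, and are finite in number.

\begin{lemma}\label{lem:G}
The set $\G$ is open, dense and connected. Its preimage in $\mathcal R$ is semialgebraic.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:span} and the transitivity of $\Gamma$ on non-separating curves, none of their traces is constant. Each $\chi$ equals $-1$ on one of these curves, so it does not act trivially. Its fixed set in $\Ms$ is therefore a closed symplectic submanifold of codimension at least two. The lemma follows from the description above.
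\end{proof}

\section{A Dihedral Handle}\label{sec:p}

\begin{prop}\label{prop:p}
There is a point $p\in\Ms$ whose stabilizer $H\subset\Gamma$ has the following properties.
\begin{enumerate}
\item The derivatives at $p$ of the elements of $H$ are dense in $\Sp(T_p\Ms)$.
\item Some element of $H$ has derivative $\id$ at $p$, but is not the identity near $p$.
\end{enumerate}
\end{prop}

Fix standard generators, and write $u'=u^{-1}K$ for $u\in\mathcal U$.

\begin{lemma}\label{lem:rho0}
There are $\rho_0\in\mathcal R$ and a circle subgroup $T$ such that $A\in T$, $B\in T^\perp$, $K=A^2\ne\pm1$, and, for all $u\in\mathcal U$ and $i<g$:
\begin{enumerate}
\item[(i)] $u$ does not commute with $K$;
\item[(ii)] $\tr u+\tr u'\neq0$;
\item[(iii)] $Q_i\im P_i$ and $P_i\im Q_i$ do not commute with $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions involve only $\pi_1(M')$. Any representation of that group extends to $\pi_1(M)$: choose $T\ni K$, a square root $A\in T$ of $K$, and $B\in T^\perp$. The conditions are Zariski open and $\mathcal R$ is irreducible, so it suffices to satisfy them one at a time.

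Let $u=C_j$. Then $u'$ can be chosen non-central and conjugated independently of $u$, which gives (i). The trace of $u'$ is non-constant unless $g=1$ and $m=2$. In that case (ii) holds by admissibility.

Let $u=P_i$ or $Q_i^{-1}$, and give it a non-central value of non-zero trace. Then $u'=vw$, where $v$ is an arbitrary conjugate of $u^{-1}$, and $w$ is the product of the remaining factors and can be chosen independently. Varying $v$ gives (i). It also gives (ii) if $w$ can be non-central. Otherwise $g=2$, $m=0$ and $w=\sigma=1$, so that $\tr u+\tr u'=2\tr u\ne0$.

Finally, take a representation satisfying (i) for all $u$, and replace $Q_i$ by $Q_i\im P_i/|\im P_i|$. This leaves $K$ unchanged and gives the first condition of (iii). The second is symmetric.
\end{proof}

Call two curves $\alpha,\beta$ \emph{linked} at a point if $\omega(\xi_\alpha,\xi_\beta)\ne0$ there. A family of curves is \emph{connected} if the resulting graph is connected. Put $B_j=BA^j$.

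\begin{lemma}\label{lem:basis}
At $[\rho_0]$ there is a connected family of curves $\alpha_1,\dots,\alpha_d$, containing $A$, $B_0$ and $B_1$, such that the $\xi_{\alpha_i}$ form a basis of the tangent space.
\end{lemma}

\begin{proof}
Consider the family $\mathcal S$ of the curves
$$A,\ B_0,\ B_1,\ B_2,\qquad u'B_0,\ u'B_1,\ u^{-1}A\quad(u\in\mathcal U),\qquad P_i,\ Q_i .$$
Its vectors span, by Lemma~\ref{lem:span}(1) with $\mathcal W=\{1,A,KB_0,KB_1\}$. We check that it is connected, using Lemma~\ref{lem:handles} and \eqref{eq:bracket}. Note that $AB_j$ represents the curve $B_{j+1}$, and that $B_j$ and $AB_j$ lie in $T^\perp$.
\begin{itemize}
\item $B_j$ is linked to $B_{j+1}$, since $\langle AB_j,B_j\rangle=\frac12\tr A\ne0$.
\item $u'B_j$ is linked to $B_{j+1}$. Indeed $\langle AB_j,u'B_j\rangle=\frac12\tr(u^{-1}A)$, and $\tr A\cdot\tr(u^{-1}A)=\tr u+\tr u'\neq0$.
\item $A$ is linked to $u'B_0$ or $u'B_1$. Indeed $u'\notin T$, so the projections of $u'B$ and $u'BA$ to the plane of $T$ are non-zero. They differ by the factor $A$, so they are not both real.
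\item $u^{-1}A$ is linked to $B_0$ or $B_1$, since it does not lie in $T$.
\item $P_i$ is linked to $u'B_0$ or $u'B_1$, where $u=Q_i^{-1}$. Indeed the derivative of $\tr(Q_iKB_j)$ along the flow of $P_i$ is a non-zero multiple of $\tr(Q_i\im P_i\,KB_j)$, and (iii) applies. The same argument works for $Q_i$, with $u=P_i$.
\end{itemize}

Choose a curve $\beta=u'B_j$ of $\mathcal S$ linked to $A$. The identity $f_{B_2}+f_{B_0}=f_Af_{B_1}$ shows that $\xi_{B_2}$ lies in the symplectic plane spanned by $\xi_{B_0},\xi_{B_1}$. So $\{A,B_0,B_1,\beta\}$ is connected. Its vectors are independent, because $\xi_A$ is $\omega$-orthogonal to that plane but not to $\xi_\beta$.

Now suppose that a connected independent subfamily of $\mathcal S$ spans a proper subspace $E$. Some edge of $\mathcal S$ joins a vector in $E$ to a vector outside $E$. The latter is not $\omega$-orthogonal to $E$, so it is linked to the subfamily and can be added to it. Repeating this gives a basis.
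\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:p}]
The angles $\theta_{\alpha_i}$ are local coordinates at $[\rho_0]$. Choose $p$ nearby with all these angles in $\pi\mathbb Q$, with $\theta_{B_0}=\theta_{B_1}=\pi/2$, and with $\theta_A/\pi$ of large denominator $q$. The conclusion of Lemma~\ref{lem:basis} still holds at $p$.

By \eqref{eq:trans}, the group of derivatives contains a non-trivial transvection along each $\xi_i=\xi_{\alpha_i}(p)$. Identify $\mathfrak{sp}(T_p\Ms)$ with $\operatorname{Sym}^2T_p\Ms$. The Lie algebra of the Zariski closure contains each $\xi_i^2$, and
$$\{\xi_i\xi_j,\xi_k^2\}=2\omega(\xi_j,\xi_k)\,\xi_i\xi_k+2\omega(\xi_i,\xi_k)\,\xi_j\xi_k .$$
Taking $i=j$ gives the products of linked vectors. Induction along paths in the graph gives all products. So the derivatives are Zariski dense.

On a neighborhood of $p$ we have the trace identity
\begin{equation}\label{eq:cheb}
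f_{B_j}=\frac{\sin(j\theta_A)\,f_{B_1}-\sin((j-1)\theta_A)\,f_{B_0}}{\sin\theta_A}.
\end{equation}
Hence at $p$ every $B_j$ has trace zero, and
$$s_j:=\omega(\xi_{B_0},\xi_{B_j})=\frac{\sin(j\theta_A)}{\sin\theta_A}\,\omega(\xi_{B_0},\xi_{B_1}).$$
Choose $j$ with $|\sin(j\theta_A)|=\sin(\pi/q)$. Since $q$ is large, $0<|s_j|<1$. The derivatives of $\tau_{B_0}^4$ and $\tau_{B_j}^4$ act on the plane of $\xi_{B_0},\xi_{B_j}$ by
$$\begin{pmatrix}1&\pm s_j\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\\mp s_j&1\end{pmatrix},$$
and trivially on its $\omega$-orthogonal complement. By the Shimizu--J{\o}rgensen inequality \cite{Be}, they generate a discrete group only if $s_j^2\ge1$. So the closure of the group of derivatives has a non-zero Lie algebra. By Zariski density this is an ideal, hence all of $\mathfrak{sp}$. This proves (1).

The curves $A$ and $B$ are not linked at $p$. So the derivatives of $\tau_A^{2q}$ and $\tau_B^4$ commute, and their commutator has derivative $\id$. Near $p$, the fixed set of $\tau_B^4$ is $\{f_{B_0}=0\}$. By \eqref{eq:cheb}, $f_{B_{\pm2q}}$ does not vanish identically on this hypersurface near $p$, so $\tau_A^{2q}$ does not preserve it. Hence the two germs do not commute. This proves (2).
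\end{proof}

Fix analytic Darboux coordinates $z\in\R^d$ centered at $p$. For $k\ge1$, let $H_k$ be the group of those $\gamma\in H$ for which
$$\gamma(z)=z+V_\gamma(z)+O(|z|^{k+2}),$$
with $V_\gamma$ homogeneous of degree $k+1$. Then $\gamma\mapsto V_\gamma$ is a homomorphism from $H_k$ to the space $\mathcal V_k$ of Hamiltonian fields of homogeneous polynomials of degree $k+2$.

\begin{cor}\label{cor:lead}
There is $\kappa\ge1$ such that the image of $H_k$ spans $\mathcal V_k$ for every positive multiple $k$ of $\kappa$.
\end{cor}

\begin{proof}
The span is invariant under the derivatives of $H$, hence under $\Sp(d,\R)$. This group acts irreducibly on $\mathcal V_k$, so the span is $0$ or $\mathcal V_k$. By Proposition~\ref{prop:p}(2), it is non-zero for some $k=\kappa$. The commutator $H_k\times H_l\to H_{k+l}$ induces the Lie bracket, and $[\mathcal V_k,\mathcal V_l]\ne0$. The corollary follows by induction.
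\end{proof}

\section{Approximation of Hamiltonian Flows}\label{sec:flows}

\begin{prop}\label{prop:one}
The group $\Gamma$ is flexible on some non-empty open subset of $\Ms$.
\end{prop}

\subsection{Estimates near the identity}
Consider an analytic chart $w$ whose image contains $[-2,2]^d$, and in which $\omega$ is a constant multiple of the standard form. Let $X_h$ be the Hamiltonian field of $h$ for the standard form. Hamiltonians are real at real points and are normalized by $h(0)=0$. Let $|\cdot|_R$ be the supremum norm on the complex polydisc of radius $R$. When this norm is applied to a mapping class, it is understood that its expression in the chart extends holomorphically to that polydisc.

Put $c=1/(4d)$. Two constants $a$ and $b$, depending only on $d$, will be chosen below, with $b$ much larger than $a$. For a large real number $D$ put $\epsilon=D^{-b}$. For $R\in[1/2,1]$, consider the following statement.

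\medskip
\noindent$\mathbf P(D,R)$: \emph{For every polynomial $h$ of degree at most $D$ with $|h|_R\le\epsilon$, there is $\gamma\in\Gamma$ with $|\gamma-\id-X_h|_R\le\epsilon^{3/2}$.}
\medskip

In this section $x\lesssim y$, or $x=\mathcal O(y)$, means that $|x|\le D^Cy$ for all large $D$. Here $C$ depends only on $d$, and \emph{not} on $a$ or $b$. Put $R_i=Re^{-i/D}$ for $0\le i\le10$. By Cauchy's inequalities, the first two derivatives of a function on radius $R_{i+1}$ are $\lesssim$ its norm on radius $R_i$. A polynomial of degree at most $l$ satisfies $|h|_{tR}\le t^l|h|_R$ for $t\ge1$. So for polynomials of degree at most $2D$, the norms on the radii $R_i$ are comparable, and $|X_h|_R\lesssim|h|_R$.

Let $\gamma_j=\id+v_j$ be defined on radius $R_i$, with $\sum_j|v_j|_{R_i}\le s\le\epsilon^{1/2}$. Then on radius $R_{i+2}$,
\begin{align}
\gamma_1\cdots\gamma_l&=\id+\textstyle\sum_jv_j+\mathcal O(s^2),\label{eq:prod}\\
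\gamma_1^{-1}\gamma_2^{-1}\gamma_1\gamma_2&=\id+dv_1\cdot v_2-dv_2\cdot v_1+\mathcal O(s^3).\label{eq:comm}
\end{align}
Both follow from Taylor's formula, since all intermediate points stay within radius $R_{i+1}$. The first is uniform in $l$. Moreover, if $\id+v$ is symplectic and $|v|_{R_i}\le s$, then $d(\iota_v\omega)$ is quadratic in $dv$. Poincar\'e's homotopy formula therefore gives, on radius $R_{i+2}$,
\begin{equation}\label{eq:ham}
v=X_{I(v)}+\mathcal O(s^2).
\end{equation}
Here $I(v)$ is the radial primitive of $\iota_v\omega$. The operator $I$ is linear, $|I(v)|_{R_i}\lesssim|v|_{R_i}$, and $I(X_h)=h$.

\subsection{The iteration}
We first raise the degree, at some cost in precision.

\begin{lemma}\label{lem:degree}
Assume $\mathbf P(D,R)$. Let $h$ have degree at most $(1+2c)D$, and let $|h|_R\le s$ with $\epsilon^2\le s\le\epsilon^{2/3}$. Then some $\gamma\in\Gamma$ satisfies
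$$|\gamma-\id-X_h|_{R_4}\lesssim s\epsilon^{1/2}.$$
\end{lemma}

\begin{proof}
A monomial of degree $l$, where $1\le l\le(1+2c)D$, can be written as $x^jF$. Here $x$ is a coordinate, $F$ is a monomial and $j=\lceil l/(2d)\rceil$. Let $y$ be the coordinate conjugate to $x$, and $k$ its exponent in $F$. Then
$$\{x^{j+1},\,yF\}=\pm(j+1)(k+1)\,x^jF .$$
Both entries of the bracket have degree at most $D$, since $l-j+1\le(1-4c^2)D+1$ and $D$ is large.

Rescale all monomials to have norm $1$ on radius $R$. The coefficients of $h$ are then at most $s$ in absolute value. So $h$ is a sum of $\mathcal O(1)$ terms $t\{F_1,F_2\}$, where $|t|\le s$ and $F_1,F_2$ are rescaled monomials of degree at most $D$.

Let $N=\lceil s/\epsilon^2\rceil$. For each term, apply $\mathbf P(D,R)$ to $\epsilon F_1$ and to $tF_2/(N\epsilon)$. By \eqref{eq:comm}, the commutator of the two mapping classes, taken in the appropriate order, is
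$$\id+\tfrac tNX_{\{F_1,F_2\}}+\mathcal O(\epsilon^{5/2})$$
on radius $R_2$. Let $\gamma$ be the product of the $N$-th powers of these commutators. Their displacements add up to $\mathcal O(s)$. By \eqref{eq:prod}, the error is $\mathcal O(N\epsilon^{5/2}+s^2)=\mathcal O(s\epsilon^{1/2})$.
\end{proof}

We now recover the precision, at a small cost in radius.

\begin{lemma}\label{lem:step}
For suitable $a,b$ and all large $D$, the statement $\mathbf P(D,R)$ implies $\mathbf P(D',R')$, where
$$D'=(1+c)D,\qquad R'=Re^{-\Delta},\qquad\Delta=\frac{a\log D}{D}.$$
\end{lemma}

\begin{proof}
Let $h$ have degree at most $D'$ and $|h|_{R'}\le\epsilon$. Then
$$|h|_R\le s:=\epsilon D^{(1+c)a},$$
and $s\le\epsilon^{2/3}$ if $b\ge6a$. Lemma~\ref{lem:degree} gives $\gamma_1=\id+X_h+\mathcal O(s\epsilon^{1/2})$. Put $f=I(\gamma_1-\id)-h$. By \eqref{eq:ham}, on radius $R_6$,
$$\gamma_1=\id+X_h+X_f+\mathcal O(s^2),\qquad f=\mathcal O(s\epsilon^{1/2}).$$
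Write $f=f'+f''$, where $f'$ consists of the Taylor terms of degree at most $(1+2c)D$. Each homogeneous part of $f$ has norm at most $|f|_{R_6}$ on radius $R_6$. Summing these parts gives $|f'|_R\lesssim s\epsilon^{1/2}$ and
$$|X_{f''}|_{R'}\lesssim s\epsilon^{1/2}e^{-(1+2c)D\Delta}=\epsilon^{3/2}D^{-ca}.$$
Lemma~\ref{lem:degree}, applied to $-f'$, gives $\gamma_2=\id-X_{f'}+\mathcal O(s\epsilon)$. By \eqref{eq:prod},
$$|\gamma_2\gamma_1-\id-X_h|_{R'}\le D^C\bigl(\epsilon^{3/2}D^{-ca}+\epsilon^2D^{4a}\bigr),$$
with $C$ depending only on $d$. Choose $a$ with $ca\ge C+1$. Then choose $b\ge2(4a+C+1)$, large enough also for the smallness conditions used above. The right side is at most $2\epsilon^{3/2}/D$. For large $D$ this is less than $(1+c)^{-3b/2}\epsilon^{3/2}=(D')^{-3b/2}$.
\end{proof}

The stabilizer of $p$ starts the iteration.

\begin{lemma}\label{lem:start}
For every large $D$ there is a chart in which $\mathbf P(D,1)$ holds.
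\end{lemma}

\begin{proof}
Put $z=r\zeta$ and $\zeta=(1,0,\dots,0)+w/(10\kappa)$, where $r>0$ will be small. Let $\mathcal L$ be the span of the homogeneous polynomials in $\zeta$ of degrees $2+j\kappa$, $j\ge1$.

We claim that every polynomial is a uniform limit of elements of $\mathcal L$ on the polydisc $|w|\le3$. On this polydisc $|\zeta_1^\kappa-1|<1/2$. So the binomial series expresses each integer power of $\zeta_1$ as a uniform limit of real polynomials in $\zeta_1^\kappa$. Given a monomial $F$ in $\zeta$, choose $l\ge0$ with $\zeta_1^lF\in\mathcal L$ and approximate $\zeta_1^{-l}$ in this way. This proves the claim.

In the coordinate $\zeta$, an element $\gamma\in H_k$ reads $\id+r^kV_\gamma+O(r^{k+1})$ as $r\to0$, uniformly on bounded complex sets. So for small $t$, its power with exponent $\lfloor tr^{-k}\rfloor$ converges to the flow $\exp(tV_\gamma)$. By Corollary~\ref{cor:lead}, the Hamiltonian field of any element of $\mathcal L$ has the form $V=\sum t_iV_{\gamma_i}$. Its time one map is the limit of $(\prod_i\exp(t_iV_{\gamma_i}/l))^l$ as $l\to\infty$, on any compact set on which it is defined.

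Now let $h$ be as in $\mathbf P(D,1)$. The time one map of $X_h$ is defined on the closed unit polydisc, where it equals $\id+X_h+\mathcal O(\epsilon^2)$. Approximate $h$ by an element of $\mathcal L$, then take $l$ large, and then $r$ small. For all small $r$ this gives $\gamma\in H$ with $|\gamma-\id-X_h|_1\le\frac12\epsilon^{3/2}$. The polynomials $h$ form a compact set, so it suffices to do this for finitely many of them. Hence one value of $r$ serves for all.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
Put $D_i=(1+c)^iD_0$, with $D_0$ so large that the lemmas apply and $\sum_ia(\log D_i)/D_i<\log2$. Take the chart given by Lemma~\ref{lem:start} for $D_0$. By Lemma~\ref{lem:step}, for every $i$ the statement $\mathbf P(D_i,R)$ holds with some $R\ge1/2$. Thus for each polynomial $h$ there are $\gamma_i\in\Gamma$ and positive $t_i\to0$ such that
\begin{equation}\label{eq:euler}
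(\gamma_i-\id)/t_i\longrightarrow X_h
\end{equation}
uniformly on the polydisc of radius $1/2$. The convergence then holds in $C^\infty$ on $[-\frac13,\frac13]^d$. Polynomials are $C^\infty$-dense on this cube, so a diagonal argument gives \eqref{eq:euler} there for every smooth $h$.

Let $U=(-\frac14,\frac14)^d$, and let $h$ have compact support in $U$. The convergence of Euler's method, applied to jets of each order, shows that $\gamma_i^{\lfloor1/t_i\rfloor}$ tends in $C^\infty$ on $U$ to the time one map of $X_h$. Products of such time one maps are dense in $\Ham(U)$. So $\Gamma$ is flexible on $U$.
\end{proof}

\section{Subnormal Subgroups}\label{sec:sub}

Call $\Lambda$ \emph{flexible} if every point of $\G$ has a neighborhood on which $\Lambda$ is flexible. If diffeomorphisms converge on an open set to an embedding, then their inverses converge on compact subsets of its image. We use this without comment.

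\begin{lemma}\label{lem:cons}
A flexible group $\Lambda$ satisfies the conclusions of Corollary~\ref{cor:main}.
\end{lemma}

\begin{proof}
The germs that are local limits of elements of $\Lambda$ are closed under composition and inversion. They include the germs of the elements of $\Ham(U)$, for a small Darboux ball $U$ about any $x\in\G$. This group is transitive on $U$. It also realizes every symplectic germ $\phi$ fixing $x$. To see this, join $\phi$ to its derivative by $t^{-1}\phi(tz)$, join the derivative to $\id$ in $\Sp(d,\R)$, and cut off the generating Hamiltonians. Since $\G$ is connected, (1) follows. Since $\G$ is dense, so does (2).

Let $\nu$ be an invariant Radon measure, and let $\lambda_i\to\phi\in\Ham(U)$. If $f$ is continuous with compact support in $U$, then $f\circ\lambda_i^{-1}\to f\circ\phi^{-1}$ uniformly, with supports in a fixed compact set for large $i$. So $\nu|_U$ is invariant under $\Ham(U)$, and in particular under local translations. It is therefore a multiple of $\mu|_U$. The factor is constant because $\G$ is connected.
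\end{proof}

\begin{lemma}\label{lem:normal}
Let $\Lambda$ be flexible, and let $N\lhd\Lambda$ act on $\M$ through an infinite group. Then $N$ is flexible.
\end{lemma}

\begin{proof}
Let $\Lambda$ be flexible on a non-empty open set $U$. Since $\mu$ is finite, some $\psi\in N$ acts non-trivially and satisfies $\psi(U)\cap U\ne\emptyset$. The fixed set of $\psi$ is nowhere dense, by analyticity. So there is a ball $V$ such that $V$ and $\psi(V)$ are disjoint subsets of $U$.

Let $\phi\in\Ham(V)$, and choose $\lambda_i\in\Lambda$ converging to $\phi$ on $U$. Then $\lambda_i^{-1}\to\id$ on $\psi(V)$. Hence the elements $\lambda_i\psi^{-1}\lambda_i^{-1}\psi$ of $N$ converge to $\phi$ on $V$. Thus $N$ is flexible on $V$. By normality it is flexible on $\lambda(V)$ for every $\lambda\in\Lambda$. These sets cover $\G$, by Lemma~\ref{lem:cons}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex} and Corollary~\ref{cor:main}]
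By Theorem~\ref{thm:PX}, the translates of the open set of Proposition~\ref{prop:one} cover $\G$. So $\Gamma$ is flexible. Apply Lemma~\ref{lem:normal} along a subnormal chain, and then Lemma~\ref{lem:cons}.
\end{proof}

\section{The Rate near the Fixed Point}\label{sec:rate}

\begin{prop}\label{prop:rate}
There are a non-empty open set $O\subset\Ms$ and a constant $C$ with the following property. For all $x,y\in O$ and $0<\epsilon<1/2$, some $\gamma\in\Gamma$ satisfies $\dist(\gamma x,y)<\epsilon$ and $|\gamma|\le C\log(1/\epsilon)$.
\end{prop}

\begin{proof}
We work in the coordinates $z$ at $p$. By Proposition~\ref{prop:p}(1) and compactness, there is a finite set $F\subset H$ such that every unit vector is sent to a vector of length less than $1/4$ by the derivative of some element of $F$. So for every $y$ near $0$, some $\phi\in F$ has $|\phi y|\le|y|/2$. Let $L\ge1$ be a Lipschitz constant near $0$ for the elements of $F$ and their inverses. Fix a positive multiple $k$ of $\kappa$ with $2^k\ge L$.

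For each unit vector $v$, evaluation at $v$ maps $\mathcal V_k$ onto $\R^d$, with a uniformly bounded right inverse. By Corollary~\ref{cor:lead}, the image of $H_k$ contains a lattice of $\mathcal V_k$. Hence there are a constant $C_0$ and a finite set $F'\subset H_k$ with the following property: whenever $|v|=1$ and $|w|\le L^{k+2}C_0$, some $\psi\in F'$ satisfies
\begin{equation}\label{eq:lattice}
|V_\psi(v)-w|\le C_0-1 .
\end{equation}
Indeed, $C_0$ can be chosen in terms of the lattice alone, and only finitely many lattice points are then needed.

Fix a small $r>0$. Call a pair $(x,y)$ \emph{close} if
$$0<|y|<r\qquad\text{and}\qquad|x-y|\le C_0|y|^{k+1}.$$
Given a close pair, choose $\phi\in F$ such that $y'=\phi y$ has $|y'|\le|y|/2$. Since $|y|\le L|y'|$, we have $|\phi x-y'|\le L^{k+2}C_0|y'|^{k+1}$. Apply \eqref{eq:lattice} with $v=y'/|y'|$ and $w=(y'-\phi x)/|y'|^{k+1}$, and put $x'=\psi\phi x$. Then
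$$x'=\phi x+V_\psi(y')+O(|y'|^{k+2}),$$
uniformly over $F'$. So $(x',y')$ is again close, provided $r$ is small enough.

Let $O$ be a small ball away from $0$ in which all pairs are close. Starting from $x,y\in O$, repeat the step $l$ times. This gives $x_l=\psi_l\phi_l\cdots\psi_1\phi_1x$ and $y_l=\phi_l\cdots\phi_1y$, with
$$|x_l-y_l|\le C_0r^{k+1}2^{-l(k+1)}\le C_0r^{k+1}(2L)^{-l}.$$
Apply $\phi_l^{-1},\dots,\phi_1^{-1}$ in turn to both points. Each multiplies their distance by at most $L$, and in particular they stay near $0$. So
$$\gamma=(\phi_l\cdots\phi_1)^{-1}\psi_l\phi_l\cdots\psi_1\phi_1$$
satisfies $|\gamma x-y|\le C_0r^{k+1}2^{-l}$. Its word length is $O(l)$.
\end{proof}

\section{The Non-generic Classes}\label{sec:escape}

Let $E=\M\setminus\G$. For $y\in\G$ put $\ell(y)=\log(2+1/\dist(y,E))$.

\begin{prop}\label{prop:escape}
There is $C$ such that every $y\in\G$ is moved into $O$ by a mapping class of length at most $C\ell(y)$.
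\end{prop}

We filter $E$ by closed invariant sets
$$E=E_1\supset E_2\supset E_3\supset E_4\supset E_5=\emptyset .$$
The set $E_4$ consists of the classes with central image, and $E_3$ of the abelian classes. The set $E_2$ contains in addition the finitely many classes whose image is the quaternion group or a binary tetrahedral, octahedral or icosahedral group. Put $\delta_i=\dist(\cdot,E_i)$.

\begin{lemma}\label{lem:double}
Let $e\in E_i\setminus E_{i+1}$. There are a neighborhood $U$ of $e$ and a finite set $F\subset\Gamma$, fixing $E_i\cap U$ pointwise, such that for every $y\in U$ some $\gamma\in F$ satisfies $\delta_i(\gamma y)\ge2\delta_i(y)$.
\end{lemma}

\begin{proof}
\emph{Case $i=1$ or $2$.} Near $e$, the set $E_i$ is a symplectic submanifold of $\Ms$. For $i=2$ it is a point, and for $i=1$ it is the fixed set of one character $\chi$. We claim that its conormal space at $e$ has a basis of differentials $df_\alpha$, where each $\alpha$ has non-central holonomy of fixed finite order along $E_i$. For $i=2$ this is Lemma~\ref{lem:span}(2). For $i=1$, the conormal space is the $(-1)$-eigenspace of $\chi$, and $\chi$ multiplies $df_\alpha$ by $\chi(\alpha)$. So it is spanned by the $df_\alpha$ with $\chi(\alpha)=-1$, and these $f_\alpha$ vanish on the fixed set.

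Let $l$ be a common multiple of the orders. The twists $\tau_\alpha^l$ fix $E_i$ pointwise near $e$. The vectors $\xi_\alpha$ form a basis of the symplectic normal space. By \eqref{eq:trans}, every normal vector at $e$ is expanded by one of these twists, by a factor that tends to infinity with $l$ uniformly in the vector. Fix $l$ large, and then take $U$ small.

\emph{Case $i=3$.} Choose standard generators with $A$ non-central at $e$, and let $y\notin E_3$ be near $e$. Below, implied constants are independent of $y$ and of $l$. The number $\delta=\delta_3(y)$ is comparable to the largest distance from a generator to the circle subgroup of $A$. Indeed, we may move each generator onto this circle, keeping the boundary loops in their conjugacy classes. The relation still holds, because the product of the boundary loops is then the same as at $e$.

It follows that one of the handles $(A,B)$ and $(A,u'B)$, $u\in\mathcal U$, has commutator $K'=\exp v$ with $|v|$ comparable to $\delta$. The complement of this handle has a standard generator $W$ that is non-central at $e$. Otherwise $K'$ would be a product of commutators $[P,Q]$ with $\im P$ and $\im Q$ tending to $0$ as $y\to e$. We would then have $|[P,Q]-1|=2|\im P\times\im Q|=o(\delta)$, contrary to the choice of $K'$.

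Since $\tr(K'^{-1}A)=\tr A$, we have $\langle v,\im A\rangle=O(|v|^2)$. The twist $\tau_{K'}^l$ conjugates $A$ by $\exp(\pm lv)$ and fixes $W$. For fixed $l$ and $y$ near $e$, it therefore turns the axis of $A$ through an angle comparable to $l\delta$. The axes of $A$ and $W$ were within $O(\delta)$ of each other. So if $l$ is large, $|[A,W]-1|$ becomes at least a constant times $l\delta$. This function is Lipschitz and vanishes on $E_3$, so $\delta_3(\tau_{K'}^ly)\ge2\delta$ for a fixed large $l$. These finitely many twists fix every abelian class.

\emph{Case $i=4$.} All boundary loops are central. Some standard generator of a handle, say $A$, has $|\im A|$ comparable to $\delta_4(y)$. The twist $B\mapsto BA^{2l}$ fixes $e$, and it doubles $\delta_4$ for a fixed large $l$ and $y$ near $e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:escape}]
Call $e\in\M$ \emph{good} if the conclusion holds, with some constant, for all generic $y$ near $e$. By compactness it suffices to show that every point is good. Points of $\G$ are good by Theorem~\ref{thm:PX}. Assume that all points outside $E_i$ are good, and let $e\in E_i\setminus E_{i+1}$.

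Take $U$ and $F$ from Lemma~\ref{lem:double}. The elements of $F$ are Lipschitz and fix $E_i\cap U$, so they move a point $y$ near $e$ by $O(\delta_i(y))$. Fix a small $\eta>0$. Starting from a generic $y$ within $\eta$ of $e$, apply the lemma repeatedly until $\delta_i\ge\eta$. The displacements are bounded by a geometric series with sum $O(\eta)$, so the point stays in $U$.

The mapping class $\gamma$ so obtained has length $O(\ell(y))$, because $\delta_i\ge\dist(\cdot,E)$. Since $E$ is invariant and the generators of $\Gamma$ are Lipschitz, $\ell(\gamma y)=O(\ell(y))$. Finally, $\gamma y$ lies in the compact set $\{\delta_i\ge\eta\}$, all of whose points are good. So $e$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
By Lemma~\ref{lem:G}, the function
$$\epsilon\longmapsto\inf_{y\in\M}\ \sup\{\dist(y',E):\dist(y,y')\le\epsilon/2\}$$
is positive and semialgebraic. It is therefore bounded below by a power of $\epsilon$. So any $y\in\M$ lies within $\epsilon/2$ of a generic $y'$ with $\ell(y')=O(\log(1/\epsilon))$.

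Proposition~\ref{prop:escape} gives $\gamma_1$ of length $O(\log(1/\epsilon))$ with $\gamma_1y'\in O$. The Lipschitz constant of $\gamma_1^{-1}$ is at most $\epsilon^{-C'}$, for a fixed $C'$. Choose $\gamma_0$ with $\gamma_0x\in O$. Proposition~\ref{prop:rate} gives $\gamma_2$ of length $O(\log(1/\epsilon))$ with
$$\dist(\gamma_2\gamma_0x,\gamma_1y')<\epsilon^{C'+1}/2 .$$
Then $\dist(\gamma_1^{-1}\gamma_2\gamma_0x,y)<\epsilon$. The theorem follows with $C_x=|\gamma_0|$.
\end{proof}

\appendix
\section{Proof of Theorem~\ref{thm:PX}}

This appendix uses only Section~\ref{sec:twists}, Theorem~\ref{thm:goldman}, Selberg's lemma and the following result of Biswas, Gupta, Mj and Whang \cite[Theorems A and B]{BGMW}. In positive genus, a semisimple representation into $\operatorname{SL}_2(\mathbb C)$ whose class has a finite $\Gamma$-orbit has finite or dihedral image.

Let $\rho$ be generic, so that its orbit is infinite. Take the Zariski closure in $\mathcal R$ of the preimage of the orbit, and let $V$ be an irreducible component containing infinitely many classes. Then $\dim V>3$, the points of the orbit are Zariski dense in $V$, and a finite index subgroup of $\Gamma$ preserves $V$. Call a curve \emph{constant} or \emph{variable} according to the behavior of its trace on $V$. By Lemma~\ref{lem:span}(2), some non-separating curve is variable.

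\begin{lemma}
If all non-separating curves are variable, the orbit is dense.
\end{lemma}

\begin{proof}
We use Selberg's lemma as Cantat and Loray do \cite{CL}. It gives an integer $l\geq1$ such that every torsion element of the image of $\rho$ has order dividing $l$. Choose non-separating curves $\alpha_1,\dots,\alpha_d$ whose traces are local coordinates at some irreducible point of $V$. This condition, and the conditions $\alpha_i^l\ne1$, define non-empty Zariski open subsets of $V$. So they hold at some point $x$ of the orbit, and hence near $x$.

At each point of the orbit near $x$, the $\alpha_i$ then have infinite order. So the orbit closure contains the circles of the flows $\Phi_{\alpha_i}$ through these points. Near $x$ the orbit closure is thus invariant under these flows, and it contains a neighborhood of $x$. By Theorem~\ref{thm:goldman} it is all of $\M$.
\end{proof}

It remains to exclude a constant non-separating curve. The group $\Gamma$ is generated by boundary twists and by twists in non-separating curves that pairwise meet at most once \cite[Section 4.4]{FM}. So any two non-separating curves are joined by a chain in which consecutive curves meet once. We may therefore suppose that some handle $(A,B)$ has $A$ variable and $B$ constant.

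By avoiding countably many proper subvarieties, choose a point of $V$ at which every variable curve has infinite order, and which is not $\Pin$. The last condition can be met because $\Pin$ satisfies the law $[x^2,y^2]=1$. All loops are now evaluated at this point.

\medskip
\noindent$(*)$ \emph{If a variable curve $Y$ and a constant curve $Z$ form a handle, then $Z$ is orthogonal to the circle subgroup of $Y$.}
\medskip

Indeed, a power of $\tau_Y$ preserves $V$, so $\tr(Zt)$ is constant as $t$ runs over that circle. It is therefore zero.

Let $T$ be the circle subgroup of $A$. By $(*)$, $B\in T^\perp$. So $K=A^2$ has infinite order. Also $BA$ has trace zero, and is therefore constant. Consider the linear form
$$L(x)=\tr\bigl((1+K^{-1})x\bigr)$$
on the quaternions. For a factorization $K=uu'$ we have $L(u)=\tr u+\tr u'=\tr A\cdot\tr(u^{-1}A)$.

\begin{lemma}\label{lem:L}
If $K=uu'$ is a factorization, then $u\in T$ or $L(u)=0$.
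\end{lemma}

\begin{proof}
Let $u\notin T$. Then $u'B\notin T^\perp$, so $u'B$ is variable by $(*)$. If $u^{-1}A$ were variable, $(*)$ would make it orthogonal to $B$ and $BA$, and $u$ would lie in $T$. So $u^{-1}A$ is constant. Now $(*)$ for the handle $(u^{-1}A,u'B)$ gives $\tr(u^{-1}A)=0$.
\end{proof}

\begin{lemma}\label{lem:three}
There is no factorization of $K$ into three non-central factors, one of which lies outside $T\cup T^\perp$.
\end{lemma}

\begin{proof}
We may write it as $K=xyz$ with $y\notin T\cup T^\perp$. First note that if one of three factors is a non-central $t\in T$, then an adjacent factor $w$ lies in $T\cup T^\perp$. For if $w\notin T$, Lemma~\ref{lem:L} shows that $L$ vanishes at $w$ and at the product of $w$ and $t$, which forces $w\in T^\perp$.

It follows that $x,z\notin T$, and so $xy=Kz^{-1}\notin T$. If $xyx^{-1}\in T$, the same remark for the factorization $(xyx^{-1},x,z)$ shows that $x$ normalizes $T$, and then $y\in T$. Hence $L$ vanishes at $x$, $y$, $xy$ and $xyx^{-1}$. Apply $L$ to the identity
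$$xyx^{-1}=\tr(x)\,xy-\tr(xy)\,x-y+\tr(y).$$
Since $L(1)=2+\tr K\ne0$, we get $\tr y=0$. Together with $L(y)=0$ this gives $y\in T^\perp$, a contradiction.
\end{proof}

Since the representation is not $\Pin$, some $u\in\mathcal U$ lies outside $T\cup T^\perp$. Remove from $M'$ the pair of pants of a factorization $K=uu'$. The remaining surface has the non-central boundary loop $u'$. As long as it has positive genus, its group is generated by non-separating simple loops, so we can cut it along a non-central one. When it has become planar, we obtain a factorization of $K$. After merging the central boundary loops with their neighbors, this reads
$$K=x_1\cdots x_l,\qquad l=2g-2+m\geq2,$$
with $x_1=\pm u$ and all $x_i$ non-central.

Suppose $l\ge3$. By Lemma~\ref{lem:three}, $x_3\cdots x_l$ is central. So $l\ge4$, the element $x_4\cdots x_l$ is non-central, and $x_1x_2=\pm K$. Apply the lemma to
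$$(x_1,\ x_2x_3,\ x_4\cdots x_l)\quad\text{and}\quad(Kx_1K^{-1},\ Kx_2K^{-1}x_3,\ x_4\cdots x_l).$$
The second factorization comes from a twist in $x_1x_2$. Both middle factors must be central, so $Kx_2K^{-1}=\pm x_2$. Then $x_2$ commutes with $K^2$ and lies in $T$. So does $x_1$, a contradiction.

Hence $l=2$, and Lemma~\ref{lem:L} gives $\tr x_1=-\tr x_2$. If $(g,m)=(1,2)$, this says that $c_1=-\sigma c_2$. If $(g,m)=(2,0)$, then $\tr x_2=\sigma\tr x_1$. Here $\tr x_1\neq0$, since otherwise $L(x_1)=0$ would put $x_1$ in $T^\perp$. So $\sigma=-1$. In both cases $(M,\mathcal C)$ is not admissible. This proves Theorem~\ref{thm:PX}. \qed

\end{document}
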